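# The Potts model on planar maps with prescribed face degrees is differentially algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernardi and Bousquet-Mélou proved that the $q$-state Potts generating functions of general planar maps and of triangulations are differentially algebraic in the size variable, and predicted equations of orders 5 and 4. We prove differential algebraicity, for indeterminate $q$, for all face weights with a rational generating function. This includes $d$-angulations, bounded face degrees and bipartite maps. The result holds in every variable other than $q$, including the catalytic one, with an explicit bound on the order. We show that the true orders for general maps and triangulations are 3 and 2, and we give explicit equations for triangulations and quadrangulations.

## 1. Introduction

Maps are planar and rooted, and the map with one vertex and no edge is included. Put $\beta=\nu-1$. The Potts polynomial of a map $\mathfrak m$ is
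$$P_{\mathfrak m}(q,\nu)=\sum_{S\subseteq E(\mathfrak m)}q^{\mathrm c(S)}\beta^{|S|},$$
where $\mathrm c(S)$ is the number of components of the spanning subgraph $S$. It counts $q$-colourings of the vertices with weight $\nu$ per monochromatic edge. Given face weights $g_1,g_2,\dots$, let $g(m)=\sum_{d\ge1}g_dm^{d-1}$ and
$$M(y)=\sum_{j\ge0}M^{(j)}y^j=\frac1q\sum_{\mathfrak m}P_{\mathfrak m}(q,\nu)\,w^{\mathrm v(\mathfrak m)}t^{\mathrm e(\mathfrak m)}y^{\deg(\text{root face})}\prod_{\text{other faces }f}g_{\deg f}.$$
Here $\mathrm v$, $\mathrm e$ and, below, $\mathrm f$ count vertices, edges and faces. We name three cases:

- general maps, $g=1/(1-m)$, with $M_1:=M(1)$;
- triangulations, $g=m^2$ and $t=1$, with $T_j:=M^{(j)}$ (deleting the root loop gives $T_1=\nu T_2$);
- quadrangulations, $g=m^3$ and $t=1$, with $Q:=M^{(2)}$.

The *order* of a series in a variable $\xi$ is the least order of a non-trivial polynomial differential equation in $\xi$ that it satisfies, with coefficients polynomial in all the variables. Equivalently, it is the transcendence degree, over the rational functions, of the field generated by the series and its $\xi$-derivatives. The series is *D-algebraic* in $\xi$ if this order is finite.

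### Previous results

Tutte [1] found a second-order equation for $T_2$ at $\nu=0$. Bernardi and Bousquet-Mélou proved that $M_1$ and $T_1$ are algebraic when $q=2+2\cos(j\pi/m)\ne0,4$ [2]. They then proved that, for indeterminate $q$, these series are D-algebraic in $t$ and in $w$ respectively [3]. They predicted orders 5 and 4, reached orders 3 and 2 only in special cases, and did not obtain an explicit equation for $T_1$. To my knowledge, [3] remains the best result for general $q$. The recent paper [4] determines the minimal polynomial of $T_1$ at $q=3$.

For other face degrees, results are known at particular values of $q$. The Ising model ($q=2$) with bounded degrees is algebraic [5]. The limit $q\to0$ on $d$-angulations is D-algebraic [6], and so is the series of properly 3-coloured quadrangulations [7]. Matrix integrals and loop models give elliptic parametrisations for triangulations and general maps [8–12].

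### New results

Fix positive integers $k_0,\dots,k_{r-1}$ and take
$$g(m)=\sum_{j=0}^{k_0}a_{0j}m^j+\sum_{p=1}^{r-1}\sum_{j=1}^{k_p}\frac{a_{pj}}{(1-\theta_pm)^j},\tag{1}$$
with indeterminates $a_{pj}$ and $\theta_p$. Every rational power series is a specialisation of some such $g$. Put
$$k=\sum_pk_p,\qquad n=k+r,\qquad \omega=\tfrac12(k-1)(k+2r).$$

**Theorem 1.** *Consider the series $M^{(j)}$ $(j\ge0)$ and $M(\theta_p)$ $(1\le p<r)$, together with all their partial derivatives in $t,w,\nu,a,\theta$. They generate a field of transcendence degree at most $\omega$ over $\mathbb Q(q,\nu,w,t,a,\theta)$.*

*The series $M(y)$ and all its partial derivatives in $t,w,\nu,a,\theta,y$ generate a field of transcendence degree at most $\omega+k$ over $\mathbb Q(q,\nu,w,t,a,\theta,y)$.*

*Both bounds persist, for the remaining variables, when some of $q,\nu,w,a,\theta$ are given complex values.*

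For example, when the non-root faces have degree at most $d\ge3$, with arbitrary weights, each $M^{(j)}$ has order at most $(d-2)(d+1)/2$ in each variable other than $q$.

**Theorem 2.** *For indeterminate parameters, $M_1$ has order exactly $3$ in $t$, and $T_1$ has order exactly $2$ in $w$. Moreover, the series $\bar M(x,y)$ of [3, §3], which counts general maps by both root-vertex degree and root-face degree, is D-algebraic in each of $t,w,\nu,x,y$.*

In the next theorem, primes denote $d/dw$, $h=q\nu/\beta$, and $J$ abbreviates $w-\nu S$.

**Theorem 3.** *(a) Let $T=T_2=T_1/\nu$. There is a series $S$ with $S(0)=0$ such that*
$$w-S+\beta(2\nu ST'+6wT'-10T)=2hJ^2,\tag{2}$$
$$\begin{aligned}&3J\big[(4-q)\beta S'-q(1-2\nu T')J'-6q\nu JT''\big]\\&\qquad=2S\big[2(4\beta+q-2q\nu^2T')J'+(\beta+8q\nu^2J-2\nu\beta^2T')T''\big].\end{aligned}\tag{3}$$
*With $T=O(w^2)$, these equations determine $T$ and $S$.*

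*(b) The series $Q$ has order at most $3$ in $w$. Let $A=Q'-\frac23$. There are series $S,Z$ with $(A,S,Z)=(-\frac23,0,-\frac29)$ at $w=0$ such that*
$$2J\big[3q(AJ'-2A'J)+(6-2q)\beta S'\big]=3\beta S\big[(1+3hJ)A'+(6-2q-3hA)J'\big],\tag{4}$$
$$3(Z'J-ZJ')=\beta(AS'-3A'S),\tag{5}$$
$$(1+3hJ)Z'-6hZJ'=2q(2A'J-AJ').\tag{6}$$
*These equations and initial values determine $A$, $S$ and $Z$.*

Equation (2) is a quadratic equation for $S$, so (3) is a second-order equation for $T$. At $\nu=0$ we get $S=w+10T-6wT'$, and (3) becomes Tutte's equation
$$2(1-q)w+(w+10T-6wT')T''+(4-q)(20T-18wT'+9w^2T'')=0.$$

### Method and credits

From two root-edge decompositions we construct a multivalued vector function $F(x)\in\mathbb C^k$. Its monodromy is generated by reflections and depends only on $q$. Varying the other parameters is therefore an isomonodromic deformation, and this yields the differential equations. Tutte's invariants and special values of $q$ play no role.

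The auxiliary series in §2 is a combinatorial version of the auxiliary matrix used in [8, 9, 12]. The factorisation (10) is modelled on the loop equation of the two-matrix model [13]. The system in §4 is a form of Dubrovin's isomonodromy equations for semisimple Frobenius manifolds, and the coordinates $\tau$ imitate his flat coordinates [14]. Everything needed from these ideas is proved below.

## 2. Two functional equations

We work on the dual map. A *configuration* is a map $G$ with a set $O$ of *open* edges; the other edges are *closed*. Its weight is
$$q^{\mathrm c(O)-1}\,b^{\#\text{closed edges}}\,z^{\mathrm f(G)}\prod_{\text{non-root vertices }v}g_{\deg v}.$$
Number the half-edges at the root vertex counterclockwise from the root corner. Let $H_{i,j}$ be the total weight of the configurations of root degree $i+j$ in which the last $j$ of these half-edges are closed. In particular $H_{0,0}=z$.

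Suppose $G$ is dual to $\mathfrak m$ and its closed edges are dual to $S$. Euler's relation gives $\mathrm c(O)=|S|-\mathrm v(\mathfrak m)+\mathrm c(S)+1$ and $\mathrm e(G)=(\mathrm v(G)-1)+(\mathrm f(G)-1)$. Hence
$$M^{(j)}=\frac{H_{j,0}}{qt}\quad\text{under the substitution}\quad z=qwt,\quad b=\beta/q,\quad g_d\mapsto tg_d.\tag{7}$$

**Lemma 4.** *For $i,j\ge0$,*
$$H_{i+1,j}-H_{i,j+1}=\sum_{d\ge1}g_dH_{i+d-1,j}+\sum_{l=0}^{i-1}H_{l,0}H_{i-1-l,j},\tag{8}$$
$$H_{0,j+1}=b\sum_{l=0}^{j-1}H_{0,l}H_{0,j-1-l}+qb\,(H_{1,j}-H_{0,j+1}).\tag{9}$$

*Proof.* The left side of (8) counts the configurations of $H_{i+1,j}$ in which half-edge $i+1$ is open. If its edge leads to another vertex, of degree $d$, contract it. This replaces the half-edge by $d-1$ unconstrained ones, preserves $\mathrm c(O)$ and $\mathrm f(G)$, and is reversible. If the edge is a loop, its other half is among the first $i$ half-edges. The loop then splits the configuration in two, and both $\mathrm c(O)-1$ and $\mathrm f(G)$ are additive.

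In (9) all half-edges at the root are closed. If the first belongs to a loop, split in the same way. Otherwise, open its edge. This joins the root vertex, which was isolated in $O$, to another component, and so divides the weight by $qb$. The resulting configurations are exactly those counted by $H_{1,j}-H_{0,j+1}$. ∎

Define
$$H(m,x)=\sum_{i,j}\frac{H_{i,j}}{m^{i+1}x^{j+1}}=\frac{W(x)}m+\frac{W_1(x)}{m^2}+\cdots,\qquad R(m)=\sum_i\frac{H_{i,0}}{m^{i+1}},$$
$$V(m)=m-g(m),\qquad Y(m)=V(m)-R(m),\qquad h=q+1/b.$$
Under (7), $h=q\nu/\beta$ as before. Let $P(m,x)$ be the part of $g(m)H(m,x)$ with non-negative powers of $m$. Equation (8) reads $(mH-W)-(xH-R)=gH-P+RH$, that is,
$$(Y(m)-x)(1-H(m,x))=V(m)-x-W(x)+P(m,x)=:E(m,x).\tag{10}$$
Equation (9) reads
$$h\,(xW-z)=W^2+qW_1.\tag{11}$$

## 3. A vector function with constant monodromy

Fix a transcendental number $q\in\mathbb C$. There remain $n+2$ complex parameters: the $a_{pj}$, the $\theta_p$, $z$ and $b$. It will suffice to work on a small open set of these.

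### 3.1 Choice of parameters

There are at most $12^e$ maps with $e$ edges. So if $|g_d|,|z|\le\varepsilon$ and $|b|\le2$, the configurations with $e$ edges have total absolute weight at most $|z|(C\varepsilon)^e$, where $C=36\max(1,|q|)$. Fix $\varepsilon$ small in terms of $q$, with $C\varepsilon\le1/64$. Then $|H_{i,j}|\le2|z|\,8^{-i-j}$. Thus $H,R,W,W_1$ converge for $|m|,|x|>1/8$ and are uniformly $O(z)$ for $|m|,|x|\ge1/4$.

There is a rational function $V_*$ of degree $k$ with the following properties: it has a pole of order $k_0$ at $\infty$, finite poles of orders $k_1,\dots,k_{r-1}$, and $n-2$ other critical points, which are simple and have distinct critical values. Indeed, a permutation of cycle type $(k_p)$ is a product of $k-r$ transpositions. Appending $r-1$ transpositions that link the cycles, each written twice, gives a transitive factorisation of length $n-2$. Riemann's existence theorem provides the corresponding cover, and it has genus $0$ by the Riemann–Hurwitz formula.

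After affine changes of source and target, $V_*(0)=0$, $V_*'(0)=1$, and $0$ is not a critical value. Now replace $V_*$ by $\Lambda V_*(m/\Lambda)$ with $\Lambda$ large. Then $m-V_*(m)$ has the form (1) and has modulus less than $\varepsilon$ on $|m|\le2$, and all critical values have modulus greater than $3$.

We take $V$ close to $V_*$, $b$ close to $1$, and $z\ne0$ sufficiently small.

### 3.2 The roots of $E$

We have
$$P(m,x)=\frac1{2\pi\mathrm i}\oint_{|\zeta|=1}\frac{g(m)-g(\zeta)}{m-\zeta}\,H(\zeta,x)\,d\zeta.$$
So $P$ is rational in $m$, has denominator dividing $\Delta(m)=\prod_{p\ge1}(1-\theta_pm)^{k_p}$, and is $O(m^{k_0-1})$ at infinity. Therefore $\Delta E$ is a polynomial of degree $k$ in $m$, whose leading coefficient does not depend on $x$. Let $m_1(x),\dots,m_k(x)$ be its roots, for $x$ in $\mathcal O=\{|x|>1/4\}$. Let $\mathcal D=\{|x|<1/2\}$.

**Lemma 5.**

1. *For $|x|\ge2$, the $m_j(x)$ are the solutions of $Y(m)=x$ in $|m|>1$.*
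2. *On $\mathcal O$ the roots are distinct except at $n-2$ points $u_1,\dots,u_{n-2}$. At each of these, two roots meet in a square-root branch point.*
3. *On $\mathcal O\cap\mathcal D$ the roots are single-valued. They can be numbered so that $m_1=x+O(\varepsilon)$ and $m_2,\dots,m_k$ extend holomorphically to $\mathcal D$.*

*Proof.* On $|m|=1$, both $Y-m$ and $Y'-1$ are $O(\varepsilon)$. In $\Omega=\{|m|>1\}\cup\{\infty\}$, the function $Y$ has $k$ poles and $Y'$ has $n-2$, counted with multiplicity. By the argument principle, $Y'$ has $n-2$ zeros in $\Omega$. They are close to those of $V_*'$. So they are simple, and their critical values $u_i$ are distinct, with $|u_i|>3$.

Likewise, $Y(m)=x$ has $k$ solutions in $\Omega$ if $|x|\ge2$, and $k-1$ solutions if $x\in\mathcal D$. By (10), for $x\in\mathcal O$ these solutions are roots of $\Delta E$. This proves 1, and proves 2 for $|x|\ge2$. For $1/4\le|x|\le2$ the roots are simple at $z=0$, where $E=V-x$, and hence also for small $z$.

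On $\mathcal D$ the $k-1$ solutions in $\Omega$ are simple, so they are holomorphic functions $m_2,\dots,m_k$. The remaining root is close to the solution of $V(m)=x$ in the unit disc. ∎

### 3.3 The invariant quadratic form

Take logarithms in $\Delta E=\Delta\cdot(Y-x)\cdot(1-H)$ and expand at $m=\infty$. The coefficients of $m^{-1}$ and $m^{-2}$ give
$$\sum_jm_j=A_1(x)+W,\qquad\sum_jm_j^2=A_2(x)+2W_1+W^2.\tag{12}$$
Here $A_1$ and $A_2$ come from the factor $\Delta\cdot(Y-x)$. They are polynomials in $x$, and $\deg A_1\le1$. Eliminating $W$ and $W_1$ from (11) and (12) shows that
$$q\sum_jm_j^2+(2-q)\Big(\sum_jm_j\Big)^2-2\big((2-q)A_1+hx\big)\sum_jm_j\tag{13}$$
is a polynomial in $x$.

Define a bilinear form on $\mathbb C^k$ by
$$B(\xi,\xi')=q\sum_j\xi_j\xi'_j+(2-q)\sum_j\xi_j\sum_j\xi'_j.$$
Put $\delta=q+k(2-q)$, which is non-zero, and
$$s(x)=s_1x+s_0=\frac{(2-q)A_1(x)+hx}{\delta},\qquad F(x)=\big(m_j(x)-s(x)\big)_{1\le j\le k}.$$
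Since $B(\xi,(1,\dots,1))=\delta\sum\xi_j$, statement (13) says that $B(F,F)$ is a polynomial in $x$.

We now continue $F$ into $\mathcal D$. Write $\mathbf e_j$ for the unit vectors, so that $B(\mathbf e_1,\mathbf e_1)=2$. The vector $F^\perp=F-\frac12B(F,\mathbf e_1)\mathbf e_1$ depends only on $F_2,\dots,F_k$, and is therefore holomorphic on $\mathcal D$. So is
$$B(F,\mathbf e_1)^2=2B(F,F)-2B(F^\perp,F^\perp).$$
On the annulus $\mathcal O\cap\mathcal D$,
$$B(F,\mathbf e_1)=qm_1+(2-q)W-hx=-x/b+O(\varepsilon).$$
This has no zero there and has winding number $1$. Hence its square has exactly two zeros $u_{n-1},u_n$ in $\mathcal D$.

These two zeros are distinct. Otherwise $B(F,\mathbf e_1)$, then $F$, and then $W=\sum m_j-A_1$ would extend holomorphically to $\mathcal D$. This is impossible because $\frac1{2\pi\mathrm i}\oint W\,dx=z\ne0$.

Thus $F$ has permutation monodromy in $\mathcal O$, while a loop around $u_{n-1}$ or $u_n$ in $\mathcal D$ acts by the $B$-reflection in $\mathbf e_1$. Both representations preserve $B$ and are trivial on the annulus. By van Kampen's theorem they glue to a representation
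$$\rho:\pi_1\big(\mathbb C\setminus\{u_1,\dots,u_n\},\tfrac13\big)\to O(B),$$
and $F$ continues along every path, with monodromy $\rho$.

Restrict the parameters to a small polydisc $\mathcal P$, centred at a point with $V=V_*$. Then $F$ and the $u_i$ depend holomorphically on the parameters, while $\rho$ does not depend on them.

## 4. The differential system

In this section and the next, primes denote $d/dx$.

### 4.1 Sections

Fix paths from $1/3$ to each $u_i$ and to $\infty$, each contained in $\mathcal O$ or in $\mathcal D$. The local monodromy at $u_i$ is the reflection in a constant vector $\mathbf r_i$ with $B(\mathbf r_i,\mathbf r_i)=1$. This vector is $\mathbf e_1/\sqrt2$ or has the form $(\mathbf e_j-\mathbf e_l)/\sqrt{2q}$.

A *section* is a multivalued $\mathbb C^k$-valued function $\Theta$ with monodromy $\rho$ and polynomial growth at infinity, which near each $u_i$ has the form
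$$\Theta=\Theta^\perp(x)+(x-u_i)^{-1/2}f(x)\,\mathbf r_i,\qquad \Theta^\perp,f\text{ holomorphic},\quad B(\Theta^\perp,\mathbf r_i)=0.$$
Put $\psi_i(\Theta)=f(u_i)$ and $\psi=(\psi_i)_{1\le i\le n}$. By §3, $F$ is a section with $\psi(F)=0$. Hence $F'$ is a section. Because $\rho$ is constant, $\partial F$ is also a section for every vector field $\partial$ on $\mathcal P$, and
$$\psi_i(\partial F)=-(\partial u_i)\,\psi_i(F').\tag{14}$$

By Lemma 5, as $x\to\infty$ the roots $m_j$ fall into $r$ cycles, of lengths $k_p$, one for each pole of $V$. The components of a section in cycle $p$ are the $k_p$ determinations of a single Puiseux series
$$\sum_{\sigma\in\mathbb Z/k_p}\Theta[p,\sigma]\,x^{-\sigma},$$
where $\mathbb Z/k_p$ denotes the set of multiples of $1/k_p$. Call $\Theta$ *bounded* if only $\sigma\ge0$ occurs. Let
$$I=\{(p,\sigma):0\le p<r,\ \sigma=0,\tfrac1{k_p},\dots,1\},\qquad \ell(\Theta)=(\Theta[\alpha])_{\alpha\in I}.$$
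Then $|I|=n$. For $\alpha=(p,\sigma)$ write $\sigma_\alpha=\sigma$, and let $D=\operatorname{diag}(\sigma_\alpha)$.

Let $\Theta,\tilde\Theta$ be bounded sections. Then $B(\Theta,\tilde\Theta)$ is single-valued, is bounded at infinity, and has at most simple poles at the $u_i$, with residues $\psi_i(\Theta)\psi_i(\tilde\Theta)$. Its coefficient of $x^{-1}$ at infinity is the sum of these residues. Therefore
$$\psi(\Theta)^{\mathsf T}\psi(\tilde\Theta)=\ell(\Theta)^{\mathsf T}\eta\,\ell(\tilde\Theta),\tag{15}$$
where
$$\eta_{(p,\sigma),(p',\sigma')}=\mathbf 1_{\sigma+\sigma'=1}\big(qk_p\mathbf 1_{p=p'}+(2-q)k_pk_{p'}\mathbf 1_{\sigma\in\{0,1\}}\big).$$
The block $\eta^0=(\eta_{(p,1),(p',0)})_{p,p'}$ has determinant $q^{r-1}\delta\prod k_p\ne0$. So $\eta$ is invertible.

### 4.2 Coordinates

The expansion of $F$ in cycle $p$ is
$$-s_1x+\mathbf 1_{p=0}\,\lambda x^{1/k_0}+\sum_{0\le\sigma\le1}\tau_{p,\sigma}x^{-\sigma}+o(x^{-1}),\tag{16}$$
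where $\lambda\ne0$ and $\tau=\ell(F)$.

**Lemma 6.** *The $n+2$ functions $(\lambda,s_1,\tau)$ are coordinates on $\mathcal P$, and the parameters $a,\theta,z,b$ are rational functions of them.*

*Proof.* By (12), $A_1$ is the polynomial part of $\sum m_j$ at infinity:
$$A_1=\mathbf 1_{k_0=1}\lambda x+\sum_pk_p(\tau_{p,0}+s_0).$$
The definition of $s$ then gives
$$qs_0=(2-q)\sum_pk_p\tau_{p,0},\qquad h=\delta s_1-(2-q)\mathbf 1_{k_0=1}\lambda.$$
This determines $b$, and the expansions of all $m_j=F_j+s$ up to $o(x^{-1})$.

Now revert these expansions, using $Y(m_j(x))=x$. For $p\ge1$ we obtain the pole $1/\theta_p$ and the principal part of $Y$ there, which is that of $V$. For $p=0$ we obtain $Y$ modulo $O(m^{-2})$ at infinity. Since $Y=V-z/m+O(m^{-2})$, this gives the polynomial part of $V$, hence $V$, and then $z$.

All these operations are rational and regular at the points considered. So the map from the parameters to $(\lambda,s_1,\tau)$ has a holomorphic left inverse, and the two dimensions agree. ∎

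Let $\Phi$ be the $k\times n$ matrix with columns $\Phi_\alpha=\partial F/\partial\tau_\alpha$. By (16), these columns are bounded sections and $\ell(\Phi)=\mathrm{Id}$. Let $\Psi=\psi(\Phi)$, an $n\times n$ matrix. By (15), $\Psi^{\mathsf T}\Psi=\eta$. So $\Psi$ is invertible.

**Lemma 7.** *A bounded section $\Theta$ with $\ell(\Theta)=0$ or $\psi(\Theta)=0$ is zero.*

*Proof.* By (15), $\Psi^{\mathsf T}\psi(\Theta)=\eta\,\ell(\Theta)$, so the two conditions are equivalent. If they hold, then $\Theta=o(1/x)$, and $x\Theta$ is again a bounded section with $\psi=0$. By induction, all Puiseux coefficients of $\Theta$ vanish. ∎

### 4.3 The equations

Let $U=\operatorname{diag}(u_i)$. For a vector field $\partial$ on $\mathcal P$, set
$$N=\Psi^{-1}U\Psi,\qquad K=\Psi^{-1}(\partial U)\Psi,\qquad c=\ell(F')=\frac\lambda{k_0}\mathbf e_{(0,\,1-1/k_0)}-s_1\sum_p\mathbf e_{(p,0)}.$$
Note that $c_\alpha=0$ when $\sigma_\alpha=1$. Put $\tilde c_\alpha=c_\alpha/(1-\sigma_\alpha)$ if $\sigma_\alpha<1$, and $\tilde c_\alpha=0$ otherwise.

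**Proposition 8.** *We have*
$$\Phi'\,(x-N)=-\Phi D,\qquad\partial\Phi=-\Phi'K,\qquad F=\Phi\,(x-N)\,\tilde c,\tag{17}$$
$$\eta N\text{ is symmetric},\qquad N_{(p,0),(p',1)}=\mathbf 1_{p=p'},\tag{18}$$
$$KN=NK,\qquad\partial N_{\gamma\alpha}=(1+\sigma_\gamma-\sigma_\alpha)K_{\gamma\alpha},\tag{19}$$
$$\tau_\gamma=-\sum_{\alpha:\,\sigma_\alpha<1}\frac{N_{\gamma\alpha}\,c_\alpha}{1+\sigma_\gamma-\sigma_\alpha}.\tag{20}$$
*Moreover, $c,Nc,\dots,N^{n-1}c$ is a basis of $\mathbb C^n$ at every point of $\mathcal P$.*

*Proof.* **Equations (17).** Let $\Psi_i$ be row $i$ of $\Psi$, so that $\Psi_iN=u_i\Psi_i$ and $\Psi_iK=(\partial u_i)\Psi_i$. The coefficients of $(x-u_i)^{-3/2}\mathbf r_i$ in $\Phi'$ and in $\partial\Phi$ are $-\frac12\Psi_i$ and $\frac12(\partial u_i)\Psi_i$. These terms cancel in
$$\Phi'\,(x-N)+\Phi D\qquad\text{and}\qquad\partial\Phi+\Phi'K,$$
so the columns of both matrices are sections. They are bounded and have $\ell=0$, because $\ell(x\Phi')=-D$ and $\ell(\Phi')=\ell(\partial\Phi)=0$. By Lemma 7 they vanish.

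The section $F-\Phi\,(x-N)\tilde c$ has $\psi=0$. It is bounded by (16) and the choice of $\tilde c$. So it vanishes too.

**Equations (18).** The matrix $\eta N=\Psi^{\mathsf T}U\Psi$ is symmetric. Let $\alpha=(p,1)$ and $\gamma=(p',1)$. The function $B(\Phi_\alpha,\Phi_\gamma)$ is $\eta^0_{pp'}x^{-2}+o(x^{-2})$ at infinity, and therefore equals $\sum_i\Psi_{i\alpha}\Psi_{i\gamma}/(x-u_i)$. Comparing coefficients of $x^{-2}$ gives $(\eta N)_{\alpha\gamma}=\eta^0_{pp'}$. Since $\eta^0$ is invertible, this is the second assertion.

**Equations (19).** The matrices $K$ and $N$ commute by definition. Apply $\partial$ to the first equation of (17). Separately, apply $d/dx$ to it and multiply by $K$. This gives
$$-\Phi''K(x-N)-\Phi'\,\partial N=\Phi'KD,\qquad\Phi''\,(x-N)K+\Phi'K=-\Phi'DK.$$
Adding, we get $\Phi'\,(\partial N-K-DK+KD)=0$. If $\Phi'v=0$ for a vector $v$ independent of $x$, then $\Phi v$ is constant, so $\Psi v=0$ and $v=0$. Hence $\partial N=K+DK-KD$.

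**Equation (20).** Expanding the first equation of (17) at infinity gives, for the row vectors $\Phi[p,\sigma]$,
$$\Phi[p,\sigma+1]\,(\sigma+1-D)=\sigma\,\Phi[p,\sigma]\,N\qquad(\sigma\ge0).\tag{21}$$
In particular, for $\gamma=(p,\sigma)\in I$,
$$(1+\sigma_\gamma-\sigma_\alpha)\,\Phi_\alpha[p,\sigma+1]=\sigma_\gamma N_{\gamma\alpha}.\tag{22}$$
The third equation of (17) gives $\tau_\gamma=\sum_\alpha(\Phi_\alpha[p,\sigma+1]-N_{\gamma\alpha})\tilde c_\alpha$. Substituting (22) yields (20).

**The basis.** Lemma 7 gives $F'=\Phi c$. So (14) reads $\Psi_{i\alpha}=-(\partial u_i/\partial\tau_\alpha)(\Psi c)_i$. As $\Psi$ has no zero row, every entry of $\Psi c$ is non-zero. The $u_i$ are distinct, so the vectors $U^j\Psi c=\Psi N^jc$, for $0\le j<n$, are independent. ∎

## 5. Proof of Theorem 1

**A differential field.** Let $L$ be the field of meromorphic functions on $\mathcal P$ generated over $\mathbb C$ by $\lambda$, $s_1$ and the entries of $N$. By (20) it contains $\tau$, and by Lemma 6 it contains the parameters.

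Let $\partial$ be a coordinate derivative for $(\lambda,s_1,\tau)$. Differentiating (20) and using (19) gives
$$(Kc)_\gamma=-\partial\tau_\gamma-\sum_{\sigma_\alpha<1}\frac{N_{\gamma\alpha}\,\partial c_\alpha}{1+\sigma_\gamma-\sigma_\alpha}\in L.\tag{23}$$
Since $KN^jc=N^jKc$ and the vectors $N^jc$ form a basis, $K$ has entries in $L$. By (19), so does $\partial N$. Thus $L$ is stable under these derivations. By Lemma 6 and the chain rule, it is also stable under the derivatives in $a,\theta,z,b$.

By (18), $\eta N$ is a symmetric matrix with a prescribed $r\times r$ diagonal block. So $L$ is generated over $\mathbb C$ by $2+\binom{n+1}2-\binom{r+1}2$ elements. The $n+2$ parameters are algebraically independent, hence
$$\operatorname{trdeg}\big(L/\mathbb C(a,\theta,z,b)\big)\le\binom n2-\binom{r+1}2=\omega.$$

For $\sigma>0$ the matrix $\sigma+1-D$ is invertible. So (21) and (17) show that all Puiseux coefficients of $\Phi$ and $F$ are polynomials in $\lambda$, $s_1$ and the entries of $N$. By series reversion, $L$ contains all Laurent coefficients of $Y$, and hence of $R=V-Y$, at every pole of $V$. In particular it contains every $H_{j,0}$ and every $R(1/\theta_p)$.

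**The catalytic variable.** Let $m(x)$ be a root in cycle $0$, with $x$ in a small disc far from the origin. Let $\varphi(x)$ be the corresponding row of $\Phi$. By (17), the field $L'=L(x,\varphi)$ is stable under $d/dx$ and under all parameter derivatives, and it contains $m=\varphi\,(x-N)\tilde c+s(x)$.

Column $(p,1)$ of $\Phi\,(x-N)$ is a bounded section with $\psi=0$, so it is zero. By (18), this expresses $\varphi_{(p,0)}$ over $L(x)$ in terms of the $k$ entries $\varphi_\alpha$ with $\sigma_\alpha>0$. Therefore $\operatorname{trdeg}(L'/L)\le k+1$, and
$$\operatorname{trdeg}\big(L'/\mathbb C(a,\theta,z,b,m)\big)\le\omega+k.$$
Now take $m$ instead of $x$ as the independent variable. The new derivations are $(m')^{-1}\partial_x$ and $\partial-(\partial m)(m')^{-1}\partial_x$, and they preserve $L'$. Finally, $R(m)=V(m)-x$ lies in $L'$.

**Return to formal series.** Adjoin $t$. The substitution (7) is then birational, and $M(y)=R(1/y)/(qty)$. So any $\omega+1$ series from the first family of Theorem 1, or any $\omega+k+1$ from the second, satisfy a non-zero polynomial relation on an open set of the variables with $t$ near $1$. The coefficients of this relation are complex polynomials in the variables.

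By §3.1 the series converge for $|t|<2$, so the relation is an identity of power series in $t$. Its existence, with given degree bounds, means that a homogeneous linear system over $\mathbb Q(q)$ has a non-zero complex solution. That system then has a non-zero solution over $\mathbb Q[q]$. Since $q$ is transcendental, the relation holds for indeterminate $q$.

**Specialisation.** To give a variable $\xi$ the value $\xi_0$, first divide the relation by the largest power of $\xi-\xi_0$ that divides all its coefficients. Setting $\xi=\xi_0$ then leaves a non-zero relation. ∎

For $d$-angulations with $d\ge3$, the same argument allows us to set $t=1$, since the coefficient of each power of $w$ is a polynomial in $t$.

## 6. Proof of Theorem 2

### Upper bounds

General maps have $(k_0,k_1)=(1,1)$, $a_{0j}=0$ and $a_{11}=\theta_1=1$. So $M_1=M(\theta_1)$ and $\omega=3$. Triangulations have $k=2$ and $r=1$, so $\omega=2$.

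The functional equation in [3, §3] is linear in $\bar M(x,y)$, with coefficient $1+O(t)$. It therefore expresses $\bar M(x,y)$ rationally in the variables, $\bar M(1,y)=M(y)/w$ and $\bar M(x,1)$. By planar duality, $\bar M(x,1)$ is obtained from $\bar M(1,x)$ by the birational substitution
$$(\nu,w,t)\mapsto\big(1+q/\beta,\ 1/(qw),\ tw\beta\big).$$
Theorem 1 now shows that all derivatives of $\bar M(x,y)$ lie in a field of finite transcendence degree.

### Lower bounds

Substitute $q=(\mu-1)\beta$ and $w=u/\beta$. Then $\beta w^{\mathrm v}P_{\mathfrak m}/q$ becomes $u^{\mathrm v}$ times the Tutte polynomial of $\mathfrak m$ at $(\mu,\nu)$. Specialising $\mu=\nu=1$ cannot increase the order. So it suffices to prove the lower bounds for maps weighted by their number of spanning trees.

We use two standard facts from differential Galois theory [15].

- The transcendence degree of the field generated by a solution of a linear differential equation and its derivatives is the dimension of its orbit under the Galois group.
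- An irreducible algebraic subgroup of $SL_2(\mathbb C)$ containing a non-trivial unipotent element is $SL_2(\mathbb C)$.

The second fact gives the following criterion.

$(*)$ *Suppose that a second-order Fuchsian equation has integer exponents at all finite points, non-integer exponents at infinity, and a logarithmic solution at some finite point. Then its Galois group is $SL_2(\mathbb C)$.*

Indeed, the Wronskian is rational, and the logarithm gives a unipotent element. A solution with rational logarithmic derivative would be a rational function, which the exponents at infinity forbid. So the group is irreducible.

**Triangulations.** In the dual map, cut the edges outside the spanning tree, as in Mullin [16]. This leaves a planted binary tree with $2i$ leaves and a non-crossing matching of these leaves. So the specialisation of $\beta T_1$ is $\sum_{i\ge1}\mathrm{Cat}_{2i-1}\mathrm{Cat}_i\,u^{i+1}$, where $\mathrm{Cat}_i$ is the Catalan number. Its second derivative is
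$$2\,{}_2F_1\big(\tfrac34,\tfrac54;2;64u\big).$$
The exponents are $\{0,-1\}$ at $0$, $\{0,0\}$ at $1/64$, and $\{\frac34,\frac54\}$ at infinity. So $(*)$ applies, the orbit has dimension $2$, and the order is at least $2$.

**General maps.** By Mullin's formula [16], the specialisation of $tM_1/w$ is
$$G(t)=\sum_{i,j\ge0}\binom{2i+2j}{2i}\mathrm{Cat}_i\mathrm{Cat}_j\,u^it^{i+j+1}.$$
Thus $G'=\sum_e\binom{2e}e\mathcal N_et^e$, where $\mathcal N_e=\frac1{e+1}\sum_i\binom{e+1}i\binom{e+1}{i+1}u^i$ is a Narayana polynomial. These polynomials satisfy the classical recurrence
$$(e+2)\mathcal N_e=(2e+1)(1+u)\mathcal N_{e-1}-(e-1)(1-u)^2\mathcal N_{e-2}.$$
Specialise $u=4$ and write $\vartheta=t\,d/dt$. The recurrence shows that $f=G'$ solves
$$(2\vartheta+1)(2\vartheta+3)f=3f/\Pi,\qquad\Pi=(1-4t)(1-36t).\tag{24}$$
The exponents are $\{0,-2\}$ at $0$, $\{0,1\}$ at each root of $\Pi$, and $\{\frac12,\frac32\}$ at infinity. A solution holomorphic at a root of $\Pi$ must vanish there, so a logarithm occurs. By $(*)$, the Galois group of (24) is $SL_2$.

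Let $\mathcal V$ be the three-dimensional space of primitives of solutions of (24), and let $\Gamma$ be its Galois group. The action of $\Gamma$ on $\mathcal V/\mathbb C$ has image $SL_2$. Its kernel is an $SL_2$-stable subspace of $\operatorname{Hom}(\mathcal V/\mathbb C,\mathbb C)$, and so is either zero or the whole space. In the second case the orbit of $G$ has dimension $3$, as required.

Suppose instead that the kernel is zero. Then $\Gamma\cong SL_2$, and $\mathbb C$ has an invariant complement in $\mathcal V$. This complement gives an equivariant linear choice of a primitive for each solution $f$. By Cramer's rule the chosen primitive is $R_0f+R_1f'$, where $R_0,R_1$ are $\Gamma$-invariant and hence rational.

Put $\hat f=t^{3/2}f$, so that (24) becomes $\hat f''=3\hat f/(4t^2\Pi)$. The primitive takes the form $\chi_0\hat f-\chi\hat f'$, where $\chi=t^{3/2}X$ and $X$ is rational. Differentiating gives $\chi_0=\chi'$ and $\chi''-3\chi/(4t^2\Pi)=t^{-3/2}$, that is,
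$$(2\vartheta+1)(2\vartheta+3)X-3X/\Pi=4/t.$$
Comparing pole orders shows that $X$ has no pole in $\mathbb C^*$. It must then vanish at both roots of $\Pi$. At infinity the equation forces $\deg X=-1$. At $0$, a lowest term $t^j$ of $X$ contributes $4j(j+2)t^j$, so $j\ge-2$. Thus $t^2X$ is a polynomial of degree $1$ with two distinct roots, a contradiction. ∎

## 7. Proof of Theorem 3

By Euler's relation, the rescaling $V\mapsto\Lambda V(m/\Lambda)$, $z\mapsto\Lambda^2z$ multiplies $H_{i,j}$ by $\Lambda^{i+j+2}$. It thus only rescales $m$ and $x$. So §§3–4 apply, with other radii, near $V=m-m^2$ and near $V=m-m^3$, whose critical values are distinct and non-zero.

Here $r=1$, $z=qw$ and $H_{j,0}=qM^{(j)}$. Write $j$ for the index $(0,j/k)$, and $F[\sigma]$ for $F[0,\sigma]$. The matrix $\eta$ is antidiagonal, with $k\delta$ in the two corners and $kq$ elsewhere on the antidiagonal. Also $c=-(h/\delta)\mathbf e_0+(\lambda/k)\mathbf e_{k-1}$.

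Lagrange inversion gives
$$F[\sigma]=-\frac1{k\sigma}\,[m^{-1}]\,Y(m)^\sigma\qquad(\sigma>0).$$
For every polynomial $V$ it follows that $\tau_k=z/k$, and that $F[2]=0$ when $z=0$. By (22) and (18), the entries of $N$ are power series in $w$, and $N_{k0}=2\,\partial F[2]/\partial\tau_0$ vanishes at $w=0$.

Take $\partial=d/dw$. By (19), every entry of $K$ is an explicit multiple of the derivative of the corresponding entry of $N$, except for $\kappa:=K_{0k}$.

**(a)** Here $k=2$, $\delta=4-q$ and $\lambda^2=-1$. We find
$$\tau=\Big(\frac q{2\delta},-\frac\lambda8,\frac z2\Big),\qquad F[\tfrac32]=\lambda\Big(\frac z4-\frac{H_{1,0}}2-\frac1{128}\Big).$$
By (22), $N_{12}=\partial F[\frac32]/\partial\tau_2=\lambda(\frac12-\nu T')$. Define $S$ by $N_{20}=\delta\beta S$. Then (18) and (20) give
$$N=\begin{pmatrix}\beta T'&\frac{\lambda q}\delta(\frac12-\nu T')&1\\[2pt]\frac32\lambda\delta J&\frac14+2hJ&\lambda(\frac12-\nu T')\\[2pt]\delta\beta S&\frac32\lambda qJ&\beta T'\end{pmatrix}.$$
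Entry $(2,1)$ of $KN=NK$ is the derivative of (2), and (2) holds at $w=0$. Entries $(0,0)$ and $(0,1)$ say that the two brackets in (3) equal $2\delta\beta\kappa S$ and $3\delta\beta\kappa J$ respectively. This proves (3).

For $i\ge1$, the coefficient of $w^i$ in (2) determines $[w^i]S$. The coefficient of $w^i$ in (3) then determines $[w^{i+1}]T$.

**(b)** Here $k=3$, $\delta=6-2q$ and $\lambda=-1$. We find
$$\tau=\Big(0,-\frac13,0,\frac z3\Big),\qquad F[\tfrac53]=\frac{H_{2,0}}3-\frac{2z}9+\frac1{81}.$$
The involution $V(m)\mapsto-V(-m)$ multiplies $H_{j,0}$ by $(-1)^j$, and hence multiplies $F[j/3]$ by $(-1)^{j+1}$. It fixes $m-m^3$. So (22) and (18) give $N_{ij}=0$ whenever $i\equiv j\pmod 2$.

By (22), $N_{23}=\partial F[\frac53]/\partial\tau_3=A$. Put $Z=N_{21}=2\,\partial F[\frac53]/\partial\tau_1$. For $z=0$ and $V=-3\tau_1m-m^3$ we have $F[\frac53]=-\tau_1^3/3$, so $Z(0)=-2/9$. Define $S$ by $N_{30}=\frac23\delta\beta S$. Then (18) and (20) give
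$$N=\begin{pmatrix}0&\frac q\delta A&0&1\\[2pt]\frac43\delta J&0&-\frac23(1+3hJ)&0\\[2pt]0&Z&0&A\\[2pt]\frac23\delta\beta S&0&\frac43qJ&0\end{pmatrix}.$$
Entries $(0,0)$ and $(0,2)$ of $KN=NK$ say that the two brackets in (4) equal $2\delta\beta\kappa S$ and $\frac43\delta\kappa J$ respectively. This proves (4). Entries $(2,0)$ and $(2,2)$ are (5) and (6).

For $i\ge1$, the coefficients of $w^{i-1}$ in (5) and (6) determine $[w^i]S$ and then $[w^i]Z$. The coefficient of $w^i$ in (4) then determines $[w^i]A$.

In both parts, these recursions divide only by integers and by $\beta$. So the identities, proved for transcendental $q$ and for $\nu$ in an open set, hold for indeterminate $q$ and $\nu$.

Finally, the field $\mathbb C(\nu,w,A,S,Z)$ contains the entries of $N$ and $c$. By §5 it contains $F[\frac53]$, and hence $Q$. By (23) and the argument following it, this field is stable under $d/dw$. So $Q$ has order at most $3$. ∎

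This last case shows that the bound $\omega$, which equals $5$ for quadrangulations, can be lowered by a symmetry of the weights. I do not know whether it is optimal for generic weights when $k\ge3$.

## References

1. W. T. Tutte, Chromatic solutions II, *Canad. J. Math.* 34 (1982).
2. O. Bernardi and M. Bousquet-Mélou, Counting colored planar maps: algebraicity results, *J. Combin. Theory Ser. B* 101 (2011); arXiv:0909.1695.
3. O. Bernardi and M. Bousquet-Mélou, Counting coloured planar maps: differential equations, *Comm. Math. Phys.* 354 (2017); arXiv:1507.02391.
4. M. Bousquet-Mélou and H. Notarantonio, The 3-state Potts model on planar triangulations: explicit algebraic solution, arXiv:2510.08414.
5. M. Bousquet-Mélou and G. Schaeffer, The degree distribution in bipartite planar maps: applications to the Ising model, arXiv:math/0211070.
6. M. Bousquet-Mélou and J. Courtiel, Spanning forests in regular planar maps, *J. Combin. Theory Ser. A* 135 (2015); arXiv:1306.4536.
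7. M. Bousquet-Mélou and A. Elvey Price, The generating function of planar Eulerian orientations, *J. Combin. Theory Ser. A* 172 (2020); arXiv:1803.08265.
8. J.-M. Daul, Q-states Potts model on a random planar lattice, arXiv:hep-th/9502014.
9. P. Zinn-Justin, The dilute Potts model on random surfaces, *J. Stat. Phys.* 98 (2000).
10. A. Guionnet, V. F. R. Jones, D. Shlyakhtenko and P. Zinn-Justin, Loop models, random matrices and planar algebras, *Comm. Math. Phys.* 316 (2012).
11. G. Borot, J. Bouttier and E. Guitter, Loop models on random maps via nested loops: case of domain symmetry breaking and application to the Potts model, arXiv:1207.4878.
12. M. R. Atkin, B. Niedner and J. F. Wheater, Sums of random matrices and the Potts model on random planar maps, arXiv:1511.03657.
13. B. Eynard, *Counting Surfaces*, Birkhäuser, 2016, Chapter 8.
14. B. Dubrovin, Geometry of 2D topological field theories, in *Lecture Notes in Math.* 1620, Springer, 1996.
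15. M. van der Put and M. F. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.
16. R. C. Mullin, On the enumeration of tree-rooted maps, *Canad. J. Math.* 19 (1967).
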